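\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}

\begin{document}

\title[Fox's conjecture]{A Proof of Fox's Conjecture on Bridge Numbers of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of R.~H.~Fox from 1950: the crossing number and the bridge number of every knot satisfy $c(K)\ge 3(b(K)-1)$. Equality holds only for the unknot and for connected sums of trefoils. We also prove Murasugi's extension of the conjecture to links, and show that the least crossing number of a prime link with $\mu$ components and bridge number $b\ge 3$ is $3b-\mu$.
\end{abstract}

\maketitle

Ralph Fox's note ``On the total curvature of some tame knots'' \cite{F} raises the question whether every knot satisfies $c(K)\ge 3(b(K)-1)$. Schubert's formula $b(K_1\#K_2)=b(K_1)+b(K_2)-1$, proved in \cite{S} and again by Schultens in \cite{Sc}, shows that sums of trefoils leave no room for a better inequality. Murasugi extended the conjecture to non-split links with $\mu$ components, in the form $c+\mu-1\ge 3(b-1)$, and proved it for alternating algebraic links \cite{Mu1}. The conjectured case of equality is stated in \cite{Mu2}. For arbitrary knots, the earlier bounds that we know of have $2$ in place of $3$. They come from the braid index \cite{Oh} and from the ascending number \cite{Oz}. Taniyama's recent description of the possible pairs $(c,b)$ is conditional on Fox's conjecture \cite{Tan}.

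Here we prove the conjectures of Fox and Murasugi and determine when equality holds. For prime links we obtain the stronger inequality $c+\mu\ge 3b$. Its only exceptions are the Hopf link, the trefoils and the figure eight knot, and it is sharp whenever $b\ge3$ and $1\le\mu\le b$. In particular, the smallest prime knots of bridge number $b\ge3$ have exactly $3b-1$ crossings.

The proof bounds the bridge number by the curvature of a diagram, using Milnor's idea of averaging over all directions \cite{Mi}. Minimizing this curvature is a network flow problem, of the kind introduced by Tamassia to count bends in graph drawings \cite{Tam}. We study the dual problem. It counts the hills of an integer valued function on the faces of the diagram. The number $3$ appears because a hill with only two corners is cut off by a circle through two vertices. Such circles are handled by collecting the crossings into Conway's rational tangles \cite{C} and redrawing each tangle for each direction. Schubert's formula and the results of \cite{BZ} and \cite{Me} are used only to show that the inequalities are sharp.

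\vspace{2 mm}

Throughout, $L$ is a link in $S^3$ with crossing number $c=c(L)$, bridge number $b=b(L)$ and $\mu=\mu(L)$ components. Diagrams lie in $S^2$, and a diagram of $L$ is minimal if it has $c$ crossings. Prime links are understood to be non-split and nontrivial.

\begin{defn}
A \underline{height function} on a link or tangle diagram is a continuous real function on the projection that is piecewise strictly monotone along each strand. Its \underline{critical points} are its local extrema along the strands. (A crossing may carry two of them. Endpoints of a tangle are not counted.)
\end{defn}

\begin{rem}\label{lift}
If a diagram of $L$ has a height function with $t$ critical points, then $b\le t/2$. To see this, regard the diagram as lying in a horizontal plane and lift each point to its height. We may take the height to be piecewise linear along the strands. Raising the overstrand slightly at each crossing then gives a copy of $L$ with the same number of extrema. A more elaborate lifting of this kind is used in \cite{BKVV}.
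\end{rem}

\begin{defn}
A \underline{rational diagram} is a tangle diagram with four ends, obtained from a single crossing by repeatedly adding a crossing between two adjacent ends. It is a \underline{crossing}, a \underline{clasp} or \underline{large} according as it has one, two or at least three crossings. Of the four outer regions of a clasp, the two that share an edge with its bigon are its \underline{sides}, and the other two are its \underline{tips}. Each strand of a clasp joins the two ends that bound one side.
\end{defn}

\begin{lem}\label{redraw}
(The Redrawing Lemma) Mark each end of a rational diagram ``up'' or ``down''. The same tangle has a diagram with a height function that increases outward at the ends marked up, decreases outward at the ends marked down, and has

\noindent 1) at most two critical points in all cases;

\noindent 2) one critical point, if the number of ends marked up is odd;

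\noindent 3) no critical point, for a crossing whose opposite ends are marked differently, and for a clasp with both ends at one tip marked up and both ends at the other marked down.
\end{lem}

\begin{proof}
In 3) the tangle is a braid. For 2), suppose without loss of generality that one end $y$ is marked down and the others up.

We may build the tangle so that no added crossing involves the end $y$. Indeed, if the last crossing involves $y$, flype it to the other two ends. This turns over the rest of the diagram, which remains a rational diagram. In either case, apply induction to the rest.

At the initial crossing, let the strand through $y$ be monotone and let the other strand have a minimum. The three ends other than $y$ now ascend, and the remaining crossings can be placed at successively greater heights. This proves 2). In the remaining cases, change one mark, apply 2), and insert a critical point near the end whose mark was changed.
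\end{proof}

\begin{defn}
A non-split nontrivial link is \underline{diagram-prime} if none of its minimal diagrams meets a circle transversely in two points with crossings on both sides of the circle. Prime links are diagram-prime, since otherwise a trivial summand could be erased from a minimal diagram.

A \underline{template} for $L$ is a $4$-valent graph $G\subset S^2$ with a rational diagram at each vertex, such that inserting these diagrams gives a minimal diagram of $L$. We call a vertex a crossing, a clasp or large according to its diagram. The template is \underline{taut} if it has the fewest vertices among all templates for $L$.

Let $N,S$ be two faces of $G$. The set of all vertices at which $N$ and $S$ occupy opposite corners is called a \underline{band}, provided it has at least two elements. A \underline{band circle} is a circle that consists of two vertices of the band, an arc in $N$ and an arc in $S$.
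\end{defn}

From now until the theorem, $L$ is diagram-prime, $b\ge3$, and $G$ is a taut template for $L$. Since $L$ is non-split, $G$ is connected. We color its faces in checkerboard fashion.

\begin{lem}\label{taut}
(The Band Lemma)

\noindent 1) The four corners at a vertex lie in distinct faces, two faces share at most one edge, and $G$ has at least three vertices.

\noindent 2) Each vertex lies in at most one band.

\noindent 3) Each vertex in the band of $N$ and $S$ is either large or a clasp with tips $N$ and $S$.
\end{lem}

\begin{proof}
If $G$ has one vertex, mark all its ends up and put one maximum on each of the two edges. By Lemma \ref{redraw} and Remark \ref{lift}, $b\le2$. So $G$ has at least two vertices.

Suppose one face has two corners at $v$. These corners have the same color, so they are opposite, and there is a circle through them meeting $G$ only in $v$. Push this circle off $v$, into a side containing another vertex. The result contradicts the assumption that $L$ is diagram-prime. A circle through two faces and two common edges gives the same contradiction.

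It follows that faces are bounded by simple cycles and that $G$ has no loops. If $G$ has two vertices, they are thus joined by four edges. Marking all ends of one vertex up and all ends of the other down again gives $b\le2$. This proves 1).

Suppose $u$ lies in two bands. Take a band circle through $u$ for each. The circles cross at $u$ and run through four distinct faces, so they must meet again at a vertex $v$. The same four faces then surround $v$, with the same opposite pairs. Since two faces share at most one edge, all four edges at $u$ end at $v$. This contradicts 1), and 2) follows.

If 3) fails at $v$, then $v$ is a crossing or a clasp with sides $N$ and $S$. Let $u$ be another vertex of the band. Flype the crossings of $v$ across the tangle on one side of a band circle through $u$ and $v$, and add them to the rational diagram at $u$. Rational diagrams that are turned over remain rational. We obtain a template with fewer vertices, a contradiction.
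\end{proof}

\begin{defn}
Choose a face $f_\infty$ and an edge $e_\infty$ on its boundary. If the band of $N$ and $S$ has $k$ vertices, then the complement of $\overline N\cup\overline S$ consists of $k$ open disks, the \underline{gaps} of the band. The gap whose closure contains $e_\infty$ is \underline{outer} and the others are \underline{inner}. No inner gap contains $f_\infty$. The inner gaps arrange the vertices of the band in a row.

In each band that contains a clasp, choose one clasp as the \underline{leader}, and call the other vertices of that band \underline{followers}. The corners of a follower in $N$ and $S$ are \underline{lateral}. Its \underline{inward} corner is the one that faces the leader along the row, and the opposite corner is \underline{outward}. A clasp that is not a follower is \underline{rigid}. A large vertex that is not a follower is \underline{free}.
\end{defn}

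Thus each vertex is exactly one of the following: a crossing, a rigid clasp, a follower, a free vertex. Let $m$ be the number of followers that are clasps, and set
\[
\omega=\tfrac12\,\#\{\text{followers}\}+\#\{\text{free vertices}\}.
\]

\begin{rem}\label{nest}
Call the side of a band circle that does not contain $e_\infty$ its inside. Two band circles from different bands have no common vertex and at most one common face. So they can be drawn to cross at most once, and are then disjoint by parity. Hence their closed insides are disjoint, or one lies in the interior of the other.
\end{rem}

\begin{lem}\label{comp}
(The Component Lemma) $m\le\mu-1$.
\end{lem}

\begin{proof}
Let $u$ be a follower that is a clasp, and let $w$ be the next clasp along the row in the direction of the leader. Let $\Delta_u$ be the closed inside of a band circle through $u$ and $w$. By Lemma \ref{taut}, both clasps present a side to $\Delta_u$. A strand that enters either clasp from $\Delta_u$ therefore returns to $\Delta_u$. So the component $K_u$ of $L$ through the two edges at $u$ in $\Delta_u$ uses only edges in $\Delta_u$. In particular it does not contain $e_\infty$.

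Let $u'$ be another such follower. If it lies in the same band, then $\Delta_u$ and $\Delta_{u'}$ have no common edge. Otherwise, by Remark \ref{nest}, they are disjoint, or one of them, say $\Delta_{u'}$, lies in the interior of the other and so contains no edge at $u$. In all cases $K_u\ne K_{u'}$.
\end{proof}

We measure angles in full turns, so that a right angle is $\frac14$.

\begin{defn}
An \underline{angle assignment} gives each corner $q$ of $G$ an angle $a(q)\ge0$, with sum $1$ at each vertex, subject to these rules. At a crossing, opposite angles are equal. At a rigid clasp, the tips have angle $0$ and the sides have angle $\frac12$. At a follower, the inward angle is $0$ and the outward angle is $\frac12$. At a free vertex there is no further condition. The assignment is \underline{square} if all angles at crossings are $\frac14$.

The \underline{excess} of a face $f$ is
\[
\rho(f)=\epsilon_f-\sum_{q\in f}\bigl(\tfrac12-a(q)\bigr),
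\]
where $\epsilon_{f_\infty}=-1$ and $\epsilon_f=1$ otherwise. An \underline{angle structure} consists of an angle assignment and a real number $x(e)$ for each oriented edge, changing sign when $e$ is reversed, such that
\[
\sum_{e\in\partial f}x(e)=\rho(f)\quad\text{for every face } f .
\]
Here $\partial f$ is oriented with $f$ on its left. The \underline{curvature} of the structure is $\kappa=\sum|x(e)|$, summed over unoriented edges.
\end{defn}

One should think of $x(e)$ as the amount by which $e$ bends to the left. No actual drawing with these angles will be needed. If $G$ has $V$ vertices then it has $V+2$ faces, so $\sum_f\rho(f)=0$.

\begin{rem}\label{gb}
Consider any connected graph in $S^2$ with angles summing to $1$ at each vertex. For a set $U$ of faces, let $U^\circ$ be the interior of the union of their closures. A \underline{sector} of $U$ is a maximal run of consecutive corners in $U$ at a vertex not in $U^\circ$. Its \underline{turning} is $\frac12$ minus its total angle. Then
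\begin{equation}\label{eq:gb}
\sum_{f\in U}\Bigl(1-\sum_{q\in f}\bigl(\tfrac12-a(q)\bigr)\Bigr)
=\chi(U^\circ)-(\text{total turning of the sectors of }U).
\end{equation}
Indeed, the sum of $\frac12-a(q)$ is $\frac k2-1$ at a vertex of valence $k$ in $U^\circ$. Over a sector with $k$ corners it is $\frac{k-1}2$ plus the turning. The terms $\frac k2$ and $\frac{k-1}2$ add up to the number of edges in $U^\circ$.
\end{rem}

\begin{lem}\label{average}
(The Averaging Lemma) Every angle structure satisfies $b\le\kappa+\omega$.
\end{lem}

\begin{proof}
Subdivide each edge $e$, and share $x(e)$ equally among the new vertices in portions $y$ with $|y|<\frac12$. Give each new vertex the angle $\frac12-y$ on the left of $e$ and $\frac12+y$ on the right. In the subdivided graph, $\sum_{q\in f}(\frac12-a(q))=\epsilon_f$ for every face.

Assign to each oriented edge $d$ of this graph a direction $\theta(d)\in\mathbb R/\mathbb Z$, as follows. Reversing $d$ adds $\frac12$. Passing counterclockwise across a corner $q$, from one outgoing edge to the next, adds $a(q)$. These rules are consistent, because $S^2$ is simply connected and the increments add up to an integer around every vertex and every face. For generic $t\in\mathbb R/\mathbb Z$, say that $d$ ascends if $\theta(d)\in(t,t+\frac12)$. Exactly one orientation of each edge ascends.

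\vspace{1 mm}
Claim: There is no ascending cycle.
\vspace{1 mm}

Otherwise there is a simple one. At each of its vertices consider $\frac12$ minus the total angle on its left. This number lies in $[-\frac12,\frac12]$ and is congruent modulo $1$ to the change in $\theta$. If directions are taken in the real interval $(t,t+\frac12)$, the change in $\theta$ lies in $(-\frac12,\frac12)$, so the two are equal. These numbers therefore sum to $0$. But by (\ref{eq:gb}), applied to the side of the cycle away from $f_\infty$, they sum to $\pm1$. This proves the Claim.

We may thus give the vertices heights that increase along ascending edges. At each vertex of $G$, mark an end up if its outgoing edge ascends. Insert the diagram provided by Lemma \ref{redraw}, with its height function scaled into a small interval about the height of the vertex. Extend monotonically along the edges.

By the rules for angles, crossings and rigid clasps fall under case 3) of Lemma \ref{redraw}. At a follower, the two edges at the inward corner have the same direction and the other two have opposite directions, so case 2) applies. Hence the tangles contain at most $2\omega$ critical points in all.

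A new vertex is critical when its two outgoing edges both ascend or both descend. For uniformly random $t$ this has probability $2|y|$. So for some $t$ there are at most $2\kappa+2\omega$ critical points, and Remark \ref{lift} applies.
\end{proof}

\begin{defn}
A \underline{potential} is an integer valued function $\phi$ on the faces of $G$ that vanishes on $f_\infty$ and changes by at most $1$ across each edge. It is \underline{strict} if it changes by exactly $1$ across each edge. Let $\Phi(\phi)$ be the minimum of $\sum_f\phi(f)\rho(f)$ over all square angle assignments.

This minimum is attained by putting the whole angle of each free vertex on a corner where $\phi$ is lowest, and the whole lateral angle $\frac12$ of each follower on a lateral corner where $\phi$ is lowest. Whenever a potential is under discussion we use such an assignment.
\end{defn}

\begin{lem}\label{dual}
(The Duality Lemma) The least curvature $\kappa_0$ of a square angle structure equals the maximum of $\Phi$ over all potentials. If $\omega=0$, this maximum is attained by a strict potential.
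\end{lem}

\begin{proof}
Let $P$ be the compact polytope of real functions on the faces that vanish on $f_\infty$ and change by at most $1$ across each edge. Fix a square assignment. The equations for $x$ are solvable, since $\sum\rho(f)=0$ and the dual graph is connected. By linear programming duality, the least value of $\sum|x(e)|$ is $\max_{\phi\in P}\sum\phi(f)\rho(f)$. The last sum is affine in $\phi$ and in the angles separately, and the square assignments form a compact polytope. The minimax theorem gives $\kappa_0=\max_P\Phi$, where $\Phi$ is defined on $P$ as above.

Each $\phi\in P$ is the average over $s\in[0,1)$ of the potentials $\phi_s=\lfloor\phi+s\rfloor$. A lowest corner for $\phi$ is also lowest for $\phi_s$, so one angle assignment computes $\Phi$ for all of these functions. Hence $\Phi(\phi)$ is the average of the $\Phi(\phi_s)$, and the maximum is attained at a potential.

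If $\omega=0$, there is only one square assignment. Then $\Phi$ is linear and is maximized at a vertex $\phi$ of $P$. At a vertex of $P$, the edges across which $\phi$ changes by $\pm1$ connect all the faces. So $\phi$ is an integer whose parity is given by the checkerboard coloring, and $\phi$ is strict.
\end{proof}

\begin{defn}
Let $\phi$ be a potential, and for $j\in\mathbb Z$ set $U_j=\{f:\phi(f)\ge j\}$. A \underline{hill} at level $j$ is a component of $U_j^\circ$ that does not contain $f_\infty$. A \underline{pit} at level $j$ is a component of $S^2-U_j^\circ$ that does not contain $f_\infty$. Let $n_+$ and $n_-$ be the numbers of hills and pits, summed over all levels. Let $\tau_v$ be the total turning of the sectors at $v$ of all the $U_j$.

A sector is \underline{salient} if it has one or two corners. The \underline{fee} of a salient sector is $\frac12$ if it lies at a free vertex, $\frac23$ if it consists of just the inward corner of a follower, and $\frac13$ otherwise. Sectors with three corners have no fee.

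Set $\delta=1$ if $\phi\ge1$ on every face other than $f_\infty$ that has a vertex in common with $f_\infty$. Otherwise set $\delta=\frac13$.
\end{defn}

\begin{rem}
Since $\sum\rho(f)=0$, we have $\Phi(\phi)=\sum_j\sum_{f\in U_j}\rho(f)$. By (\ref{eq:gb}), the inner sum is $\chi(U_j^\circ)$ minus the total turning, with a further $2$ subtracted if $f_\infty\in U_j$. By Alexander duality, $\chi(U_j^\circ)-1$ is the number of components of $U_j^\circ$ minus the number of components of its complement. Therefore
\begin{equation}\label{eq:hills}
\Phi(\phi)=n_+-n_--\sum_v\tau_v .
\end{equation}
\end{rem}

\begin{lem}\label{hill}
(The Hill Lemma) The sum of all fees is at least $n_+-\delta$.
\end{lem}

\begin{proof}
Each sector belongs to at most one hill. Call a hill poor if the fees of its sectors add up to less than $1$. We show that there is at most one poor hill, and that it falls short by at most $\delta$.

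Let $H$ be a poor hill, at level $j$. Let $Z$ be the component of $S^2-H$ containing $f_\infty$. The boundary component of $H$ that faces $Z$ is a closed edge path $C$. It repeats no edge, and passes from each edge to the next through a sector of $H$. At a sector with three corners, the face on the $Z$ side of $C$ does not change. At a salient sector it does change, by Lemma \ref{taut}. Since $H$ is poor, $C$ therefore passes through either no salient sector or exactly two.

If there is none, then $Z$ is a single closed face, necessarily $\overline{f_\infty}$. Then $j=1$, $\delta=1$, and $C$ contains $e_\infty$.

Suppose there are two, at vertices $u$ and $v$. Then $H$ falls short by at most $\frac13$. The path $C$ consists of an arc along a face $N$ and an arc along a different face $S$, neither of which is in $U_j$. There are three cases.

(i) If $u=v$, the two arcs are the entire boundaries of $N$ and $S$, and $Z=\overline N\cup\overline S$. So $f_\infty$ is $N$ or $S$, and $C$ contains $e_\infty$.

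(ii) Suppose $u\ne v$ and $N,S$ have different colors. Then both sectors have two corners, so $N$ and $S$ share an edge at $u$ and an edge at $v$. By Lemma \ref{taut} these are the same edge $e$. Again $Z=\overline N\cup\overline S$. So $f_\infty$ is $N$ or $S$, and $C$ contains every edge of $f_\infty$ except $e$.

(iii) Suppose $u\ne v$ and $N,S$ have the same color. Then both sectors are single corners, and $u,v$ lie in the band of $N$ and $S$. The other vertices of $C$ have only one corner outside $U_j$, so they are not in this band. Hence $C$ bounds a gap containing $H$, and $Z$ is the complement of this gap.

This gap cannot be inner. For if the band has no clasp, then $u$ and $v$ are free and the two fees are $\frac12+\frac12$. If the band has a leader and the gap is inner, then one of the two corners is the inward corner of a follower, and the fees are $\frac23+\frac13$. So the gap is outer. Now $e_\infty$ lies both in its closure and in $Z$, hence on $C$, and $f_\infty$ is $N$ or $S$.

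In every case $H$ borders $f_\infty$ along an edge, so $j=1$. Moreover, either $e_\infty$ lies on $C$, or we are in case (ii) with $e=e_\infty$. In the latter situation no other hill at level $1$ borders $f_\infty$ along an edge. And at most one hill at level $1$ has $e_\infty$ on its boundary. So $H$ is the only poor hill.
\end{proof}

\begin{defn}
The \underline{allowance} $A_v$ of a vertex is $\frac13$ for a crossing, $\frac23$ for a rigid clasp, $\frac12$ for a follower and $0$ for a free vertex. Given a potential, the \underline{balance} of $v$ and the \underline{surplus} of the potential are
\[
\beta_v=A_v+\tau_v-(\text{sum of the fees at }v),\qquad \sigma=n_-+\sum_v\beta_v .
\]
\end{defn}

\begin{lem}\label{balance}
(The Balance Lemma) Every potential satisfies
\begin{equation}\label{eq:main}
\Phi(\phi)+\omega\le\frac{c+m}3+\delta-\sigma
\end{equation}
and $\sigma\ge0$. Only followers can have negative balance. If $v$ is free, or is a follower at whose lateral corners $\phi$ has different values, then $\sigma\ge\beta_v$.
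\end{lem}

\begin{proof}
A follower or free vertex contributes $1$ to $\omega+\sum A_v$. It contains at least three crossings, unless it is one of the $m$ clasps among the followers. Thus $\omega+\sum A_v\le(c+m)/3$. Together with (\ref{eq:hills}) and Lemma \ref{hill}, this gives (\ref{eq:main}).

Up to symmetry and the addition of a constant, the values of $\phi$ around a vertex form one of six patterns. The table lists the balances. In the row $1110$ a label names the lowest corner. In the other rows it names a highest corner.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|l|l|c}
 &\text{crossing}&\text{rigid clasp}&\text{follower}&\text{free}\\ \hline
0000&\frac13&\frac23&\frac12&0\\
1000&\frac14&\text{tip }\frac56,\ \text{side }\frac13&
 \text{inward }\frac13,\ \text{outward }\frac16,\ \text{lateral }\frac23&0\\
1100&0&\frac13&\text{inward }\frac23,\ \text{outward }\frac16&0\\
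1110&\frac1{12}&\text{tip }\frac16,\ \text{side }\frac23&
 \text{inward }0,\ \text{outward }\frac12,\ \text{lateral }\frac12&\frac12\\
1010&\frac16&\text{tip }1,\ \text{side }0&
 \text{inward and outward }0,\ \text{lateral }\frac13&0\\
2101&0&\frac13&
 \text{inward }\frac13,\ \text{outward }{-\frac13},\ \text{lateral }\frac23&\frac12
\end{array}
\]
To check the entries, note that a single corner $q$ has turning $\frac12-a(q)$, and that the sector omitting only $q$ has turning $a(q)-\frac12$. The pattern $2101$ has one sector of each of these two kinds. At a free vertex every sector has turning $\frac12$.

There is one negative entry. Call a follower $u$ with this pattern a debtor. For some $j$, its lateral faces $N,S$ have value $j$, its outward face has value $j+1$, and its inward face $g$ has value $j-1$. Let $\Gamma$ be the inner gap containing $g$, let $w$ be the band vertex at the other end of $\Gamma$, and let $g'$ be the face of $\Gamma$ at $w$. The corner of $g'$ at $w$ is the outward corner of a follower or a side of the leader.

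If $\phi(g')=j-1$, charge the debt $\frac13$ to $w$. According as the corner of $w$ opposite $g'$ has value $j-1$, $j$ or $j+1$, the balance of $w$ is $\frac13,\frac12,\frac13$ for a follower and $1,\frac23,\frac13$ for the leader. A follower is charged at most once. The leader is charged at most twice, and twice only if both its sides have value $j-1$, when its balance is $1$. So these charges are covered.

If $\phi(g')\ge j$, let $R$ be the component of $S^2-U_j^\circ$ containing $g$. It is a union of closed faces with values below $j$. It cannot leave $\overline\Gamma$ across $N$ or $S$, nor through $u$, nor through $w$. So $R$ is a pit, and we charge the debt to it.

No pit is charged twice. For suppose another debtor $u_1$, with gap $\Gamma_1$, yields the same pit. Then $\Gamma$ and $\Gamma_1$ share a face, so they belong to different bands. By Remark \ref{nest} and symmetry, we may assume that $\overline{\Gamma_1}$ lies in the open inside of a band circle through $u$ and $w$. But $u\in R\subset\overline{\Gamma_1}$, a contradiction.

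All debts are thus covered. Hence $\sigma\ge0$, and $\sigma\ge\beta_v$ for each $v$ that is neither a debtor nor charged. Debtors and charged vertices lie in bands that have a leader and satisfy $\phi(N)=\phi(S)$. This gives the last assertion.
\end{proof}

Lemmas \ref{comp}, \ref{average}, \ref{dual} and \ref{balance} already give $3(b-1)\le c+\mu-1$. We improve on this by choosing $f_\infty$ with care.

\begin{lem}\label{prime}
(The Surplus Lemma) If $L$ is diagram-prime and $b\ge3$, then $3b\le c+\mu$.
\end{lem}

\begin{proof}
For any choice of $f_\infty$ and any potential that maximizes $\Phi$,
\begin{equation}\label{eq:b}
b\le\kappa_0+\omega\le\frac{c+m}3+\delta-\sigma .
\end{equation}

Suppose first that $G$ has a band or a large vertex. If there is a band, let $f_\infty$ be one of its two faces $N,S$, and let $v$ be a vertex of the band that is not a leader. Otherwise let $v$ be a large vertex and $f_\infty$ a face at $v$. In either case $v$ is free, or is a follower with $f_\infty$ lateral.

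If $\delta=1$, the pattern at $v$ is $1110$ or $2101$ with $f_\infty$ lowest, so $\sigma\ge\beta_v\ge\frac12$. Thus $\delta-\sigma\le\frac12$ whatever the value of $\delta$. By (\ref{eq:b}) and Lemma \ref{comp}, $3b\le c+\mu+\frac12$, as required.

Now suppose that there is no band and no large vertex. Then $m=\omega=0$, and no balance is negative. Assume, for a contradiction, that $3b\ge c+\mu+1$. By Lemma \ref{dual} there are strict potentials maximizing $\Phi$. For each of them, (\ref{eq:b}) gives $\delta-\sigma\ge(\mu+1)/3$, whence
\begin{equation}\label{eq:small}
\delta=1,\qquad \sigma\le\frac{2-\mu}3 .
\end{equation}
So $\mu\le2$ and there are no pits. Since $\delta=1$, the closed face $\overline{f_\infty}$ is a component of $S^2-U_1^\circ$. Since there are no pits, it is the only component. Thus $f_\infty$ is the unique lowest face.

A strict potential orients each edge so that the higher face is on its left. Call a vertex coherent if these orientations agree along both of its strands. Only the patterns $1010$ and $2101$ occur. A crossing is incoherent exactly when its pattern is $1010$, and its balance is then $\frac16$. A clasp is incoherent exactly when its tips have different values, and its balance is then $\frac13$.

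If all vertices are coherent, the potential is the Alexander numbering of the faces of $G$ for some orientation of $L$. Up to additive constants there are $2^\mu\le4$ Alexander numberings. Call a face extreme if it is the unique lowest face for one of them. As $G$ has at least five faces, some face is not extreme. We have shown the following.

\vspace{1 mm}
($*$) If $f_\infty$ is not extreme, then every strict potential maximizing $\Phi$ has an incoherent vertex, and so has $\sigma\ge\frac16$.
\vspace{1 mm}

By (\ref{eq:small}) and ($*$), $\mu=1$.

\vspace{1 mm}
Claim: $G$ has no clasp.
\vspace{1 mm}

Let $v$ be a clasp. Suppose both its sides are extreme. The two Alexander numberings of a knot are negatives of one another, so the sides are the unique lowest and the unique highest face of one numbering. Their values differ by $2$, so all other faces have the value in between. The two sides are then the only faces of their color, and all vertices of $G$ form a band. This has been excluded.

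We may therefore take $f_\infty$ to be a side of $v$ that is not extreme. For a strict maximizing potential we have $\delta=1$, so the tips of $v$ have value $1$ and its other side has value $2$. Thus $v$ is coherent and $\beta_v=\frac13$. By ($*$) another vertex is incoherent, so $\sigma\ge\frac12$. This contradicts (\ref{eq:small}) and proves the Claim.

So every vertex is a crossing. Choose $f_\infty$ not extreme. For a strict potential each $\tau_v$ is $0$ or $\frac12$, so $2\kappa_0$ is an integer by (\ref{eq:hills}). By (\ref{eq:b}), ($*$) and the assumption $c\le3b-2$,
\[
b\le\kappa_0\le\frac c3+\frac56\le b+\frac16 .
\]
Hence $\kappa_0=b$. Take a square angle structure with this curvature.

Suppose the knot can be oriented so that $x(e)\ge0$ for all its edges. Its Alexander numbering $\phi$, normalized to vanish on $f_\infty$, then satisfies
\[
\Phi(\phi)=\sum_f\phi(f)\sum_{e\in\partial f}x(e)=\sum_e x(e)=\kappa_0 .
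\]
This contradicts ($*$). So, having oriented the knot, we find edges $e,e'$ with $x(e)>0>x(e')$.

For small $\varepsilon>0$, decrease $x(e)$ by $\varepsilon$ and increase $x(e')$ by $\varepsilon$. Then rotate clockwise by $\varepsilon$ each half-edge on the arc of the knot from the midpoint of $e$ to the midpoint of $e'$. That is, at the vertex of the half-edge, add $\varepsilon$ to the angle on its counterclockwise side and subtract $\varepsilon$ from the angle on its clockwise side.

In the equation of each face, the changes at the two ends of an intermediate edge cancel. The changes at the end of $e$ and at the start of $e'$ cancel those in $x(e)$ and $x(e')$. At each crossing, opposite half-edges are rotated together, so opposite angles remain equal. We obtain an angle structure with curvature $b-2\varepsilon$, contradicting Lemma \ref{average}.
\end{proof}

\begin{thm}
Let $L$ be a non-split link with $\mu$ components. Then
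\[
c(L)+\mu-1\ \ge\ 3\,(b(L)-1),
\]
with equality if and only if $L$ is the unknot or a connected sum of trefoils and Hopf links. In particular, every knot $K$ satisfies $c(K)\ge3(b(K)-1)$, with equality exactly for the unknot and for connected sums of trefoils.

If $L$ is prime and is not the Hopf link, a trefoil or the figure eight knot, then
\[
c(L)+\mu\ \ge\ 3\,b(L).
\]
For all $b\ge3$ and $1\le\mu\le b$, equality holds here for some prime link with $\mu$ components and bridge number $b$.
\end{thm}

\begin{proof}
Let $L$ be diagram-prime. If $b\ge3$, then $c+\mu\ge3b$ by Lemma \ref{prime}. If $b=2$, the same inequality holds unless $c+\mu\le5$. The non-split nontrivial links with $c+\mu\le5$ are the Hopf link and the trefoils, for which $c+\mu=4$, and the figure eight knot, for which $c+\mu=5$. This proves the inequality for prime links. It also proves the first inequality for diagram-prime links, with equality only for the Hopf link and the trefoils.

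For the general case we use induction on $c$. The unknot gives equality. Suppose $L$ is nontrivial and not diagram-prime. Then some minimal diagram is the connected sum of two diagrams with crossings, representing links $L_1$ and $L_2$. Both diagrams are minimal and both links are non-split, since otherwise $L$ would have a smaller diagram or would be split. So $c$ and $\mu-1$ are additive for this sum. Stacking bridge positions gives
\[
b(L)-1\le(b(L_1)-1)+(b(L_2)-1).
\]
The inequality for $L$ follows. Equality for $L$ forces equality for $L_1$ and $L_2$, so that $L$ is a connected sum of trefoils and Hopf links.

Conversely, let $L$ be a connected sum of $s$ trefoils and $t$ Hopf links. Then $\mu=t+1$ and $c\le3s+2t$. Each component of $L$ is the connected sum of the trefoils placed on it. By Schubert's formula \cite{S,Sc}, the bridge numbers of the components add up to $s+t+1$, and $b(L)$ is at least this sum. Hence $3(b-1)\ge3s+3t\ge c+\mu-1$, and equality holds.

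Finally, let $b\ge3$ and $1\le\mu\le b$. Consider the pretzel link with $\mu$ columns of two crossings and $b-\mu$ columns of three crossings, all twisted in the same sense. It has $\mu$ components. Its standard diagram has $3b-\mu$ crossings and is connected, reduced, prime and alternating, so the link is non-split and prime by Menasco's theorem \cite{Me}. Boileau and Zieschang proved that a Montesinos link with $b\ge3$ non-integral rational tangles has bridge number $b$ \cite{BZ}. The inequality for prime links now shows that its crossing number is exactly $3b-\mu$.
\end{proof}

\end{document}
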